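\documentclass[journal,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal{C}}

\begin{document}
\title{Repeat-Accumulate-Accumulate Codes Correct a Constant Fraction of Errors in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The worst-case error correction capability of repeat-accumulate-accumulate codes is studied. For every repetition factor $q\geq 3$, it is shown that almost every such code of length $n$ can be decoded from $\Omega(n)$ adversarial errors by a deterministic algorithm in time $O(n)$. The result extends to any fixed number of further accumulators and, with other outer codes, to rates arbitrarily close to one. A polynomial-time decoder is given for $q=2$.
\end{abstract}

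\textbf{\small Keywords:} {\small Turbo-like codes, repeat-accumulate codes, adversarial errors, linear-time decoding}

\section{Introduction}
A repeat-accumulate (RA) encoder \cite{djm} repeats each message bit $q$ times, permutes the result and takes prefix sums modulo two. RA codes have sublinear minimum distance \cite{ku,bms}. Permuting and accumulating once more gives the repeat-accumulate-accumulate (RAA) codes, whose distance is linear for random interleavers \cite{pfister,bms}, and further accumulators bring the distance close to the Gilbert--Varshamov bound \cite{ps,kzkc,rf}. Because their encoders are so simple, these codes and their variants are now used in proof systems \cite{blaze} and in constructions of fast classical and quantum codes \cite{br,zhang}. Bazzi, Mahdian and Spielman \cite{bms} asked whether RAA codes can be decoded efficiently. Guarantees are known for erasures \cite{gr}, and for linear programming (LP) decoding of RA codes \cite{fk,gb}, where the distance rules out correcting a linear number of worst-case errors. To our knowledge, no polynomial-time algorithm has been shown to correct a constant fraction of worst-case errors in RAA codes, for any constant $q$.

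In this paper, we give such an algorithm for every $q\geq2$. For $q\geq 3$ it is deterministic and runs in linear time. Thus RAA codes, with no change to the encoder, share the property for which Spielman's codes \cite{spielman} were built: linear-time encoding and linear-time correction of a constant fraction of errors. The repetition code may be replaced by any block code of distance at least three, so that Hamming codes give rates arbitrarily close to one. The expander arguments of \cite{ss,fmssw} do not apply directly, since the transmitted bits have degree at most two in the Tanner graph and a burst of any length violates at most two checks. Indeed, we show that a single burst of length $n^{1-\Omega(1)}$ defeats the standard LP decoder.

One step of our proof resembles the method by which Chilappagari, Nguyen, Vasic and Marcellin \cite{cnvm} determined the error correction capability of column-weight-three LDPC codes. They follow an incorrect message backwards through its neighborhood. At each step the explanation either uses a bad variable node or branches, and in the absence of short cycles this forces many distinct bad nodes. We apply a one-step count of bad nodes to graphs in which whole intervals of an accumulator are contracted, and we lengthen the intervals as the number of errors falls. Our count rests on sparsity properties that random interleavers have at all scales simultaneously. We also use flipping and unique neighbors as in \cite{ss}, the flipping of small sets as in \cite{ltz}, and error reduction at geometrically decreasing cost as in \cite{spielman}.

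Section \ref{prelim} defines the codes and the messages, determines the possible causes of an incorrect message and proves the properties of random interleavers that we need. Section \ref{main} contains the main theorem and the limitation of LP decoding. Section \ref{disc} discusses what remains open.

\section{Preliminaries}\label{prelim}
\subsection{Notation}
We identify a vector in $\F_2^n$ with its support in $[n]=\{1,\ldots,n\}$ and write $|\cdot|$ for its weight. Logarithms are to base two. A permutation $\pi$ acts by $(\pi u)_{\pi(i)}=u_i$. The accumulator $A$ and its inverse $D$ are given by
\[
(Az)_i=z_1+\cdots+z_i,\qquad (Du)_i=u_i+u_{i-1},\qquad u_0=0 .
\]
Note that $|Du|\leq 2|u|$. The \emph{ends} of an interval $[i,j]\subseteq[n]$ are the elements of $\{i,j+1\}\cap[n]$. A \emph{run} of a vector $f$ is a maximal interval contained in $f$. Distinct runs have no common end, and $Df$ is the set of all ends of runs of $f$.

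Let $\C_0$ be a binary linear code of length $q$ and let $q$ divide $n$. Given interleavers $\sigma$ and $\pi$, put
\[
\C_\sigma=\sigma\big(\C_0^{\,n/q}\big),\qquad \C_{\sigma,\pi}=\{A\pi Az: z\in\C_\sigma\}.
\]
The $q$ positions to which $\sigma$ sends one copy of $\C_0$ form a \emph{group}. When $\C_0$ is the repetition code, $\C_{\sigma,\pi}$ is an RAA code. Throughout, $\sigma$ and $\pi$ are independent and uniformly random, $q$ is fixed and $n\to\infty$. Running times refer to a RAM with $O(\log n)$-bit words that holds the interleavers as tables. Implied constants depend only on $q$.

We fix an integer $t_0$, sufficiently large in terms of $q$, and put
\[
\gamma=2^{-t_0-2},\qquad \eps=10^{-3}.
\]
The encoder produces $z\in\C_\sigma$, then $u=Az$, and then $w=A\pi u$. The received word is $r=w+e$, where $|e|\leq\gamma n$. Given estimates $z'$ and $u'$, a position $p$ is \emph{bad} if $u'_p\neq u_p$, and a group is \emph{bad} if $z'$ and $z$ differ on it. Other positions and groups are \emph{good}.

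Decoding proceeds in rounds $t=t_0,t_0+1,\ldots$ with parameters
\[
h=h_t=n2^{-t},\qquad W=W_t=2^{t-70},\qquad L=L_t=t^5 .
\]
Thus $hW=2^{-70}n$. The number $h$, which need not be an integer, will bound the number of bad positions at the start of the round.

\subsection{Hard Decision Messages}
In round $t$, divide the coordinates of $w$ into consecutive \emph{cells} of length $W$, the last of which may be shorter. A cell of length $W$ is \emph{full}. A position $p$ of $u$ \emph{lies in} the cell containing $\pi(p)$. Two distinct positions are \emph{neighbors} if they lie in the same cell or in adjacent cells. A position $p\in S$ is \emph{isolated in $S$} if it has no neighbor in $S$. The \emph{density} of a vector on a cell is the fraction of ones it has there.

Given an estimate $u'$ with error $f=u'+u$, the decoder can form
\[
g=r+A\pi u'=e+A\pi f .
\]
Cell $j$ sends the following message to every position lying in it:
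\[
\begin{cases}
0,&\text{if cells $j-1$ and $j+1$ exist and are full, and the densities of $g$ on them}\\
&\text{are both at most $1/4$ or both at least $3/4$,}\\
1,&\text{otherwise.}
\end{cases}
\]
The message received by $p$ is denoted by $\mu_p$. It is \emph{correct} if $\mu_p=f_p$.

\subsection{The causes of an incorrect message}
Suppose that cells $j-1$ and $j+1$ exist and are full. We call cell $j$ \emph{reliable} if $e$ has density at most $1/4$ on both of them, and \emph{deceptive} if $e$ has density at most $1/4$ on one and at least $3/4$ on the other. Every cell that is not reliable, including those at the boundary, is \emph{unreliable}. These notions depend only on $e$ and $t$.

\begin{lemma}\label{messages}
Let $p$ lie in cell $j$ and have no bad neighbor.

(i) If cell $j$ is reliable, then $\mu_p$ is correct.

(ii) If $p$ is bad and $\mu_p=0$, then cell $j$ is deceptive.

\noindent Moreover, if $h\geq 6000$, then at most $\eps h$ cells are unreliable and at most $3|f|+\eps h$ cells send $1$.
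\end{lemma}
\begin{IEEEproof}
In both cases cells $j\pm1$ exist and are full. Since $p$ has no bad neighbor, $A\pi f$ equals a constant $c$ on cell $j-1$ and the constant $c+f_p$ on cell $j+1$. In case (i), the two densities of $g$ are therefore within $1/4$ of these two bits, and $\mu_p=f_p$. In case (ii), $e$ equals $g$ on one of the two cells and the complement of $g$ on the other, so cell $j$ is deceptive.

At most $4\gamma n/W$ full cells have $e$-density above $1/4$. Hence at most $8\gamma n/W+3=2^{73}\gamma h+3\leq\eps h$ cells are unreliable. By (i), a reliable cell sends $1$ only if a bad position lies in it or in an adjacent cell.
\end{IEEEproof}

Unreliable cells can cover a constant fraction of the word in every round. Deceptive cells cannot, and this will give the linear running time. The proof is a standard square-function estimate.

\begin{lemma}\label{energy}
If $\phi_t$ is the number of deceptive cells in round $t$, then $\sum_{t\geq t_0}\phi_tW_t\leq 2^{13}|e|$.
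\end{lemma}
\begin{IEEEproof}
Regard $e$ as a real sequence on $\mathbb Z$ that vanishes outside $[n]$. Let $a_W(i)$ be its average on $[i,i+W-1]$, and let $\Delta_W(i)=a_W(i+W)-a_W(i)$. From $a_{2W}(i)=(a_W(i)+a_W(i+W))/2$ we get
\[
\|\Delta_W\|_2^2=4\big(\|a_W\|_2^2-\|a_{2W}\|_2^2\big).
\]
The sum of $\|\Delta_W\|_2^2$ over all powers of two $W$ is therefore at most $4|e|$.

If cell $j$ is deceptive, then $|\Delta_W|\geq1/4$ at the first coordinate of cell $j-1$ or of cell $j$. As $\Delta_W$ changes by at most $2/W$ per step, $|\Delta_W|\geq 1/8$ on the first $W/16$ coordinates of that cell. A cell arises in this way from at most two values of $j$. Hence $\|\Delta_{W_t}\|_2^2\geq \phi_tW_t/2^{11}$.
\end{IEEEproof}

\subsection{Random interleavers}
Let $t_1$ be the least $t\geq t_0$ with $10h_t<L_t$. For large $n$ we have $t_0<t_1\leq\log n$. In the rounds $t<t_1$ we have $h\geq t^5/10\geq6000$.

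In round $t$, an interval is \emph{short} if its length is less than $4L$, and \emph{long} otherwise. A \emph{link} of a set $X$ of groups is a short interval all of whose ends belong to groups in $X$.

Divide the positions of $u$ into consecutive \emph{blocks} of length $t^4$, merging any remainder into the last block. Divide them also into $t^2$ \emph{classes} according to their residues modulo $t^2$. A block $Q$ has fewer than $2t^4$ positions. The number of its positions in a given class is at least $t^2$, and lies between $|Q|/(2t^2)$ and $2|Q|/t^2$.

\begin{lemma}\label{random}
With probability $1-o(1)$, property (a) holds for all $t_0\leq t\leq t_1$, and properties (b) and (c) hold for all $t_0\leq t<t_1$.

(a) If $X$ is a set of $a\leq n2^{-t/2}$ groups, then any family of links of $X$, no two of which share an end, has at most $17a/16$ members.

(b) If $S$ is a union of blocks and $|S|\leq80h$, then each class contains at most $\eps h/t^2$ positions of $S$ that are not isolated in $S$.

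(c) For every set $U$ of at most $230h$ cells and every class, there are at most $h$ blocks in which at least half of the positions of that class lie in cells of $U$.
\end{lemma}
\begin{IEEEproof}
(a) Fix $a\geq1$ copies of $\C_0$ and reveal the images of their $qa$ coordinates under $\sigma$ one at a time. Call an image \emph{close} if it is within distance $4L$ of an earlier image or of $n+1$. Given the past, this has probability at most $8Lqa/(n-qa)\leq16Lqa/n\leq1$. Every link has a close end. The probability that (a) fails for some set of size $a$ is therefore at most
\[
\binom na2^{qa}\Big(\frac{16Lqa}{n}\Big)^{17a/16}
\leq\Big[\mathrm e\,2^q(16qL)^{17/16}\Big(\frac an\Big)^{1/16}\Big]^a\leq\Big(\frac an\Big)^{a/32},
\]
where we used $(n/a)^{1/32}\geq2^{t/64}$ and $t\geq t_0$. The last expression is at most $n^{-a/64}$ for $a\leq\sqrt n$ and at most $2^{-a}$ for all admissible $a$. The sum over $a$ and $t$ is $O(n^{-1/64}\log n)$.

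(b) Fix $S$ and a class, and let $S'$ be the part of $S$ in that class, so that $|S'|\leq160h/t^2$. Reveal $\pi$ on $S\setminus S'$ and then on $S'$, one position at a time. Call a position of $S'$ \emph{close} if it has an earlier neighbor. Given the past, this has probability at most $p_0=3W\cdot80h/(n/2)=480\cdot2^{-70}$.

A position of $S'$ that is neither isolated nor close has a later neighbor in $S'$, and that neighbor is close. Positions of $S'$ that are not close lie in distinct, non-adjacent cells, so any position is a neighbor of at most two of them. The number of non-isolated positions in $S'$ is thus at most three times the number of close ones. A failure requires more than $\kappa=h/(3000t^2)$ close positions. With $i=\lfloor\kappa\rfloor+1$, this has probability at most
\[
\binom{|S'|}{i}p_0^{\,i}\leq(480000\,\mathrm e\,p_0)^i\leq2^{-\kappa}.
\]
The set $S$ consists of at most $80h/t^4$ out of at most $n/t^4$ blocks, so there are at most $(\mathrm en/(80h))^{80h/t^4}\leq2^{80h/t^3}\leq2^{\kappa/2}$ choices of $S$. Round $t$ thus fails with probability at most $t^22^{-\kappa/2}$. If $t\geq\frac12\log n$, then $h/t^2\geq t^3/10=\Omega(\log^3n)$. Otherwise $h/t^2\geq\sqrt n/\log^2n$. The sum over $t$ is $o(1)$.

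(c) Fix $U$, a class, and $a=\lfloor h\rfloor+1$ blocks. These blocks contain $M\geq at^2$ positions of the class. The cells of $U$ cover at most $n/16$ coordinates, so at least half of the $M$ positions lie in them with probability at most $2^M16^{-M/2}\leq2^{-at^2}$. There are at most $2^{71}h$ cells. The union bound over $U$, the class and the blocks gives
\[
2^{2^{71}h}\,t^2\,(\mathrm e2^t)^a\,2^{-at^2}\leq2^{-h}.
\]
By the lower bounds on $h$ in (b), the sum over $t$ is $o(1)$.
\end{IEEEproof}

\section{The Main Theorem}\label{main}
\begin{theorem}\label{thm}
For every $q$ there is $\gamma>0$ such that the following statements hold with probability $1-o(1)$ over $\sigma$ and $\pi$.

(i) If $\C_0$ has minimum distance at least three, then a deterministic algorithm running in time $O(n)$ corrects every pattern of at most $\gamma n$ errors in every codeword of $\C_{\sigma,\pi}$.

(ii) If $\C_0$ is the repetition code of length two, then a deterministic polynomial-time algorithm finds, for every $r\in\F_2^n$, all codewords of $\C_{\sigma,\pi}$ within distance $\gamma n$ of $r$.
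\end{theorem}

\textit{Remarks:} (i) The error pattern may depend on the interleavers.

(ii) For $q=2$ the minimum distance is linear with probability close to one, but the constant depends on that probability \cite{bms,kzkc}. This is why part (ii) is stated for lists. It gives unique decoding of a linear number of errors whenever the distance is linear.

(iii) The theorem holds for any fixed number $m\geq2$ of accumulators, with arbitrary further interleavers and radius $2^{2-m}\gamma n$. Applying $D$ and the inverse of the last interleaver to the received word removes one accumulator and at most doubles the number of errors. In part (ii) the resulting list is then filtered by re-encoding.

In both parts, we show that a round halves the bound on the number of bad positions. The parts are treated separately because a configuration of bad groups is forced to branch only when $\C_0$ has distance at least three.

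\subsection{$\C_0$ has distance at least three}
Fix interleavers with the properties in Lemma \ref{random}. A round has two steps. The outer step may increase the number of bad positions by a constant factor, but it gathers them into few runs. The inner step then removes most of these runs by majority decisions on blocks.

\subsubsection{The outer step}
The input is a pair $(\hat z,\hat u)\in\C_\sigma\times\F_2^n$. For $(z',u')\in\C_\sigma\times\F_2^n$ define
\[
\Phi(z',u')=L\,|Du'+z'|+|u'+\hat u| .
\]
The elements of $Du'+z'$ are the \emph{violated checks}. Let $H$ be the graph on the groups in which two groups are adjacent if they contain positions at distance less than $4L$. Its degrees are at most $8qL$. A \emph{move} adds to $(z',u')$ a pair $(y^\circ,f^\circ)$ of one of the following types.
\begin{itemize}
\item Type 1: $y^\circ=0$, and $f^\circ$ is an interval of length at most $8L$.
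\item Type 2: for some set $P$ of at most $16q$ groups that is connected in $H$, the word $y^\circ\in\C_\sigma$ is supported on $P$, and $f^\circ$ is a union of at most $16q^2$ disjoint short intervals, each with an end in a group of $P$.
\end{itemize}
The outer step starts at $(\hat z,\hat u)$ and applies moves that decrease $\Phi$ until none is left.

\begin{lemma}\label{outer}
Let $t_0\leq t\leq t_1$. If the input has at most $h$ bad positions and at most $2h$ bad groups, then the output has at most $10h/L$ bad groups and at most $76h$ bad positions, and its bad positions form at most $19h/L$ runs.
\end{lemma}
\begin{IEEEproof}
Let $(z',u')$ be the output, and put
\[
y=z'+z,\qquad f=u'+u,\qquad s=Du'+z'=Df+y,\qquad B=\hat u+u .
\]
Let $X$ be the set of bad groups of $z'$, and let $a=|X|$. The input has at most $2h+2qh\leq3qh$ violated checks, so $\Phi\leq3qLh$ throughout. Hence $|s|\leq3qh$ and $|f|\leq h+3qLh$, and
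\[
a\leq|y|\leq|s|+2|f|\leq10qLh\leq n2^{-t/2}.
\]
Lemma \ref{random}(a) therefore applies to $X$ and its subsets.

\textit{Long runs.} Let $I\subseteq f$ be an interval with $4L\leq|I|\leq8L$. On $I$, the words $u'$ and $\hat u$ agree exactly at the positions of $B$. The move $(0,I)$ does not decrease $\Phi$, so
\[
0\leq2L+|I\cap B|-|I\setminus B| ,
\]
which gives $|I\cap B|\geq|I|/4$. Every long run can be partitioned into such intervals. The long runs of $f$ thus have total length at most $4h$, and there are at most $h/L$ of them.

\textit{Short runs.} Call a short run of $f$ \emph{tied} if all its ends belong to $y$, and \emph{loose} otherwise. A loose run has an end in $s\setminus y$ and at most one end in $y$. Let $\Gamma$ be the multigraph on $X$ with one edge for each tied run, joining the groups of its ends. A tied run with only one end gives a loop. Tied runs are links, so a component of $\Gamma$ with $a'$ vertices has at most $17a'/16$ edges.

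We cut each component with $a'>16q$ as follows. First delete the edges outside a spanning tree. There are at most $a'/16+1\leq a'/8$ of them. Root the tree, whose degrees are at most $q$. While more than $16q$ vertices remain, choose a lowest vertex whose subtree has at least $16$ vertices and detach that subtree. It has at most $1+15q$ vertices, so it is not the whole tree. This deletes at most $a'/16$ further edges. In all, at most $3a/16$ edges of $\Gamma$ are deleted, and $X$ falls into connected \emph{pieces} of at most $16q$ groups.

For a piece $P$, let $y_P$ be the restriction of $y$ to $P$. Let $f_P$ be the union of those loose runs and undeleted tied runs that have an end in $y_P$. There are at most $|y_P|\leq16q^2$ such runs, so $(y_P,f_P)$ is a move of type 2. Each loose run $I$ with no end in $y$ gives a move $(0,I)$ of type 1. List all these moves as $(y_i,f_i)$, and put $s_i=Df_i+y_i$.

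The sets $f_i$ are disjoint subsets of $f$. The sets $s_i$ are also disjoint, because the $y_i$ are disjoint, distinct runs share no end, and an end of a run of $f_i$ that belongs to $y$ belongs to $y_i$. Moreover, $s+\sum_is_i=Df^*$, where $f^*$ is the union of the long runs and the deleted tied runs. None of the moves decreases $\Phi$, so
\[
0\leq\sum_i\Big(L\big(|s+s_i|-|s|\big)+|f_i\cap B|\Big)\leq L\big(|Df^*|-|s|\big)+h .
\]
Since $|Df^*|\leq2h/L+3a/8$, we obtain
\begin{equation}\label{sbound}
|s|\leq 3h/L+3a/8 .
\end{equation}

\textit{Branching.} Every bad group contains at least three elements of $y$. We follow each element of $y$ to its cause. At most $17a/8$ of them are ends of tied runs, and at most $2h/L$ are ends of long runs. Any other element either is not an end, and then belongs to $s\cap y$, or is an end of a loose run whose other end belongs to $s\setminus y$. There are at most $|s|$ elements of these last two kinds. By (\ref{sbound}),
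\[
3a\leq\frac{17a}8+\frac{2h}L+|s|\leq\frac{5a}2+\frac{5h}L .
\]
Hence $a\leq10h/L$ and $|s|\leq7h/L$. There are thus at most $11h/L$ tied runs and $7h/L$ loose runs. Together with the long runs, this gives at most $19h/L$ runs, and $|f|\leq4L\cdot18h/L+4h=76h$.
\end{IEEEproof}

\begin{lemma}\label{outertime}
Under the hypotheses of Lemma \ref{outer}, and given the list of violated checks of the input, the outer step can be carried out in place in time $h\,t^{O(1)}$.
\end{lemma}
\begin{IEEEproof}
Call $y^\circ\cup f^\circ\cup Df^\circ$ the \emph{footprint} of a move. It has $O(L)$ elements, and the effect of the move on $\Phi$ depends only on the restrictions of $Du'+z'$ and $u'+\hat u$ to it. Since $H$ has degree $O(L)$, a given position is in the footprints of $L^{O(1)}$ moves, which can be listed and evaluated in time $L^{O(1)}$.

Keep a queue of positions, initially the violated checks. Remove a position and examine the moves whose footprints contain it. If one of them decreases $\Phi$, apply it and add its whole footprint to the queue. Repeat until the queue is empty.

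The footprint of every move that decreases $\Phi$ always meets the queue. This holds initially because $u'=\hat u$. It is preserved because applying a move alters the effect of another only if their footprints meet. As $\Phi$ is a nonnegative integer, at most $3qLh$ moves are applied, and $O(L^2h)$ positions enter the queue in total.
\end{IEEEproof}

\subsubsection{The inner step}
The input is the word $u'$ produced by the outer step. Compute the messages of all cells for $u'$. Then run the following \emph{trial} for each of the $t^2$ classes in turn, until one is accepted.
\begin{itemize}
\item Call a block \emph{suspect} if at least half of its positions in the current class receive the message $1$.
\item Complement $u'$ on every suspect block in which more than half of all positions receive $1$. Call the result $u''$.
\item Compute the messages for $u''$. If at most $h/3$ cells send $1$, accept and return $u''$. Otherwise restore $u'$.
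\end{itemize}
The classes serve only to avoid reading all $n$ messages in every round.

\begin{lemma}\label{inner}
Let $t_0\leq t<t_1$, and let $f=u'+u$ have weight at most $76h$ and at most $19h/L$ runs. Then the inner step accepts within $1+100t^2\phi_t/h$ trials, and its output has at most $h/2$ bad positions. In each trial at most $h$ blocks are suspect.
\end{lemma}
\begin{IEEEproof}
By Lemma \ref{messages}, at most $230h$ cells send $1$ for $u'$. The last assertion follows from Lemma \ref{random}(c).

Consider any estimate whose bad positions are contained in a union of blocks $S$ with $|S|\leq80h$. Summing Lemma \ref{random}(b) over the classes shows that all but $\eps h$ positions of $S$ are isolated in $S$. Isolated positions lie in distinct cells, so at most $\eps h$ of them lie in unreliable cells. By Lemma \ref{messages}(i),
\begin{equation}\label{star}
\text{all but $2\eps h$ positions of $S$ receive correct messages, from distinct cells.}
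\end{equation}

Call a block \emph{mixed} if it contains both good and bad positions of $u'$. A mixed block contains an end of a run of $f$. The mixed blocks thus have total size at most $2t^4\cdot38h/L\leq h/100$. In particular, the union $F$ of the blocks meeting $f$ has size at most $77h$.

Let $Z$ be the union of the unmixed blocks in which at least half of the messages for $u'$ are incorrect. We claim that $|Z|\leq4\eps h$. Otherwise, some union $Z'$ of these blocks satisfies $4\eps h<|Z'|\leq4\eps h+2t^4\leq h$. It receives more than $2\eps h$ incorrect messages, contrary to (\ref{star}) with $S=F\cup Z'$.

Now consider the trial for class $k$. Let $M_k$ be the union of the blocks that consist of bad positions and are not suspect. An unmixed block outside $Z\cup M_k$ is complemented if and only if its positions are bad. Hence $f''=u''+u$ satisfies
\begin{equation}\label{residual}
f''\subseteq F\cup Z,\qquad |f''|\leq h/100+4\eps h+|M_k| .
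\end{equation}
Apply (\ref{star}) to $u''$ with $S=F\cup Z$. At least $|f''|-2\eps h$ cells send $1$ for $u''$. An accepted trial therefore has $|f''|\leq h/3+2\eps h\leq h/2$.

It remains to count the rejected trials. At least $|M_k|/(4t^2)$ bad positions of class $k$ receive the message $0$ for $u'$. At most $\eps h/t^2$ of them are not isolated in $F$. By Lemma \ref{messages}(ii), the others lie in deceptive cells. Let $\psi_k$ be the number of positions of $F$ in class $k$ that are isolated in $F$ and lie in deceptive cells. Then
\[
|M_k|\leq4\eps h+4t^2\psi_k,\qquad \sum_k\psi_k\leq\phi_t .
\]
If $\psi_k\leq h/(100t^2)$, then (\ref{residual}) gives $|f''|\leq h/10$. In that case at most $3h/10+\eps h<h/3$ cells send $1$ for $u''$, and the trial is accepted. So at most $100t^2\phi_t/h$ classes are rejected. Deceptive cells are unreliable, so $\phi_t\leq\eps h$, and this is less than the number $t^2$ of classes.
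\end{IEEEproof}

\subsubsection{The decoder}
We now prove Theorem \ref{thm}(i).

\begin{IEEEproof}
Set $\hat u=\pi^{-1}Dr$, so that $|\hat u+u|=|De|\leq h_{t_0}$. Let $\hat z$ agree with $D\hat u$ on each group on which $D\hat u$ is a word of $\C_0$, and be zero elsewhere. There are at most $|D(\hat u+u)|\leq2h_{t_0}$ bad groups.

For $t=t_0,\ldots,t_1-1$, run the outer step and the inner step, and pass $(z',u'')$ to the next round. By Lemmas \ref{outer} and \ref{inner}, this pair has at most $h_{t+1}$ bad positions and at most $10h_t/L_t\leq2h_{t+1}$ bad groups. In round $t_1$, run only the outer step. It leaves at most $10h_{t_1}/L_{t_1}<1$ bad groups. Thus $z'=z$, and the decoder outputs $A\pi Az'=w$.

For the running time, we keep the estimates in arrays and the violated checks in a doubly linked list with an array of pointers. We also record the positions changed during the current step. A change of one bit costs $O(1)$ in these structures.

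To obtain the messages, we store two numbers for each dyadic interval $I$ of length at most $W$, truncated at $n$. The first is the parity of $Dg=Dr+\pi u'$ on $I$. The second is the number of nonempty prefixes of $I$ on which $Dg$ has odd parity. The numbers for $I$ are computed in constant time from those for its two halves. Building the structure costs $O(n)$, changing a bit of $u'$ costs $O(t)$, and adding a level when $W$ doubles costs $O(n/W)=O(h)$. The weight of $g$ on a cell $I$ is its second number if the earlier cells have even total parity, and $|I|$ minus that number otherwise. One pass over the cells therefore gives all their messages in time $O(h)$.

By Lemma \ref{outertime}, the outer step costs $h\,t^{O(1)}$, including these updates. A trial reads $O(n/t^2)$ messages to find the suspect blocks. As there are at most $h$ of them, the rest of the trial costs $h\,t^{O(1)}$. There are at most $\min\{t^2,1+100t^2\phi_t/h\}$ trials, and $n/h=2^{70}W$. The total time is thus
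\[
O(n)+\sum_{t=t_0}^{t_1}O\Big(n2^{-t}t^{O(1)}+\frac n{t^2}+\phi_tW_t\Big),
\]
which is $O(n)$ by Lemma \ref{energy}.
\end{IEEEproof}

\subsection{$\C_0$ is the repetition code of length two}
In this case the RA code $\C'=A\C_\sigma$ is a cycle code. Form a multigraph whose vertices are the groups and one extra vertex containing $n+1$. For $i\in[n]$, let edge $i$ join the vertices containing $i$ and $i+1$. A word $v$ is in $\C'$ exactly when $Dv$ has even weight on each group, that is, when the edge set $v$ has even degree at every group, and hence at every vertex. The degrees of the multigraph are at most four.

We use the theorem of Edmonds and Johnson \cite{ej} that a smallest edge set with a prescribed set of odd-degree vertices can be found in polynomial time, whenever one exists. It follows that a codeword of $\C'$ nearest to any given word can be found in polynomial time.

\begin{lemma}\label{count}
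With probability $1-o(1)$, for every integer $j\geq\frac12\log n$ the code $\C'$ has at most $4^j$ words of weight at most $j$.
\end{lemma}
\begin{IEEEproof}
A message of weight $a$ gives a uniformly random $z$ of weight $2a$. Exactly $\binom{i-1}{a-1}\binom{n-i}{a}$ such words have $|Az|=i$ \cite{djm}. For $i\geq a$, the identity $\binom n{2a}\binom{2a}a=\binom na\binom{n-a}a$ gives
\[
\frac{\binom{n/2}a\binom{n-i}a}{\binom n{2a}}\leq\binom{2a}a\frac{\binom{n/2}a}{\binom na}\leq2^a .
\]
The expected number of codewords of weight $i\geq1$ is thus at most $\sum_a\binom{i-1}{a-1}2^a=2\cdot3^{i-1}$. The expected number of weight at most $j$ is at most $3^j$. Apply Markov's inequality and sum $(3/4)^j$ over $j$.
\end{IEEEproof}

\begin{lemma}\label{two}
With probability $1-o(1)$, the following holds in every round with $h\geq\log n$, for every $e$ with $|e|\leq\gamma n$. If $f\in\C'$ and $|f|\leq h$, then in every $y\in\C'$ with $|y|>h/2$, fewer than half of the positions of $y$ receive incorrect messages.
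\end{lemma}
\begin{IEEEproof}
Fix $\sigma$ as in Lemma \ref{count}. Fix $t$, words $f$ and $y$ as above with $|y|=j$, and a set $U$ of at most $\eps h$ cells. Reveal $\pi$ on $f$, one position at a time, and then on $y\setminus f$. Call a position \emph{close} if it lies in a cell of $U$ or has an earlier neighbor in $f$.

Any $i$ specified positions of $f\cup y$ are all close with probability at most $(8hW/n)^i=2^{-67i}$. For the positions of $f$, this holds step by step, since at most $4hW$ of at least $n/2$ free coordinates make a position close. After that, $y\setminus f$ is mapped by a uniform injection into at least $n/2$ free coordinates, and the coordinates that make a position close form a fixed set of size at most $4hW$.

Since $|f\cup y|<3j$, the probability of at least $j/6$ close positions is at most $2^{3j}2^{-67j/6}\leq2^{-8j}$. There are at most $4^{2j}$ choices of $f$, at most $4^j$ choices of $y$, and at most $(2^{71}\mathrm e/\eps)^{\eps h}\leq2^j$ choices of $U$. Summing $2^{-j}$ over $j>\frac12\log n$ and over at most $\log n$ rounds gives $o(1)$. We may therefore assume that for all these choices fewer than $j/6$ positions are close.

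Given $e$, take $U$ to be the set of unreliable cells. By Lemma \ref{messages}(i), a position of $y$ receiving an incorrect message lies in $U$ or has a neighbor in $f$. If it is not close, then it belongs to $f$ and has a later neighbor in $f$, which is close. Any position is a neighbor of at most two positions of $f$ that are not close. Hence fewer than $3\cdot j/6$ positions of $y$ receive incorrect messages.
\end{IEEEproof}

We now prove Theorem \ref{thm}(ii).

\begin{IEEEproof}
Let $u'$ be a codeword of $\C'$ nearest to $\pi^{-1}Dr$. In each round $t\geq t_0$ with $h\geq\log n$, compute the vector of messages $\mu\in\F_2^n$, find a codeword $f'\in\C'$ nearest to $\mu$, and replace $u'$ by $u'+f'$.

Let $w=A\pi u$ be any codeword within distance $\gamma n$ of $r$. Initially $f=u'+u$ lies in $\C'$ and has weight at most $4\gamma n=h_{t_0}$. Suppose that $|f|\leq h$ at the start of a round. The new error is $y=f+f'\in\C'$. Since $|f'+\mu|\leq|f+\mu|$, the words $\mu$ and $f$ differ in at least half of the positions of $y$. Lemma \ref{two} gives $|y|\leq h/2$. After the last round, therefore, $|u'+u|<\log n$.

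By Lemma \ref{count}, $\C'$ has at most $n^2$ words of weight at most $\log n$. Each is an edge-disjoint union of cycles of length at most $\log n$. The degrees are at most four, so these cycles can be listed in polynomial time. The words are then generated from the zero word by adding one disjoint cycle at a time, discarding duplicates and words of weight above $\log n$. For each such word $y$, output $A\pi(u'+y)$ if it is within distance $\gamma n$ of $r$. The output contains $w$, and the algorithm does not depend on the choice of $w$.
\end{IEEEproof}

\subsection{Comparison with LP decoding}
The Tanner graph of an RAA code has a variable for each message bit, each $u_i$ and each $w_i$. Each accumulator step is a check. It involves three variables, except at $i=1$, where it involves two. The LP decoder of \cite{fwk} minimizes $\sum_i|\omega(w_i)-r_i|$ over all assignments $\omega$ of values in $[0,1]$ to the variables that obey the following constraints. The two values at a check of degree two are equal. The three values at any other check satisfy the triangle inequalities and have sum at most two. The next lemma uses the canonical completion of Koetter and Vontobel \cite{kv}.

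\begin{lemma}
There is $\theta=\theta(q)<1$ such that, for large $n$ and all interleavers, the LP decoder fails on some burst of $O(n^\theta)$ errors.
\end{lemma}
\begin{IEEEproof}
Send the zero word and let $e=[3,k+2]$, where $k+3\leq n$. Call the variables in checks $3$ and $k+3$ of the second accumulator the roots. Join two variables by an edge of length one if they share a check of degree three, and by an edge of length zero if they share a check of degree two. Let $d(v)$ be the distance from $v$ to the roots. Put $\omega(v)=2^{-d(v)}/4$, and then add $1/4$ to $\omega(w_i)$ for every $i\in e$.

Before the addition, the values at a check differ by a factor of at most two, so the triangle inequalities hold. They survive adding $1/4$ to two of the three values. At the two checks where only one value is raised, the values are $1/2,1/4,1/4$. The checks of degree two are unaffected, and no value exceeds $1/2$. So $\omega$ is feasible.

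The cost of $\omega$ minus the cost of the zero word is at most $\frac14(\sum_v2^{-d(v)}-k)$. For some $\Lambda=\Lambda(q)\geq4$, there are $O(\Lambda^i)$ variables with $d(v)\leq i$. Splitting the sum at $i=\log_\Lambda n$ gives $\sum_v2^{-d(v)}=O(n^\theta)$ with $\theta=1-1/\log\Lambda$. If $k$ is a large enough multiple of $n^\theta$, the zero word is not optimal.
\end{IEEEproof}

\section{Discussion}\label{disc}
We have shown that the linear minimum distance of RAA codes can be used by an efficient decoder: a constant fraction of worst-case errors is corrected, in linear time when $q\geq3$. Unlike the LP decoder, which fails on one long burst, our decoder reads the received word at a coarser resolution each time the number of remaining errors is halved.

The result is asymptotic. The fraction $\gamma$ given by the proof is extremely small, and the constant in the running time is large. We do not know whether a radius near half the minimum distance can be reached efficiently, or whether linear time is possible for $q=2$. The proof of Theorem \ref{thm}(i) uses randomness only through Lemma \ref{random}, so the same decoder works for any interleavers with the three properties listed there.

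\end{document}
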